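\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathbf W_{1,p}}
\newcommand{\U}{\mathbf U}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\frac{1}{|#1|}\int_{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Wolff potential estimates for differences of solutions,\\ and quasilinear equations with exponential reaction\\ and measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We extend the pointwise estimate of Kilpel\"ainen and Mal\'y to differences of solutions. If $1<p<N$ and $u,v$ are $p$-superharmonic in $\R^N$, with infimum zero and Riesz measures $\mu,\nu$, then
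$u\le(1+\eps)v+C\eps^{-\kappa}\W[(\mu-\nu)^+]$
everywhere, for all $\eps\in(0,1]$. The estimate has a local form and allows measurable coefficients. It implies that a fixed power of the nonlinear Green operator is subadditive, and that this operator is pointwise H\"older continuous with respect to the Wolff potential of the datum. This continuity fails in general for signed data. As an application we find the exact threshold in $a$ for the solvability of $-\Delta_pu=\lambda P(u)+\mu$ with small $\lambda>0$, where $P(u)\sim e^{au^\beta}$ and $\mu$ is any nonnegative measure with compact support. We also obtain solvability criteria for reactions of arbitrarily fast growth, and a ratio limit theorem.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^N$ be open, $1<p<N$, and $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$. We study how the value at a point of a solution of $-\Delta_pu=\mu$ depends on the nonnegative Radon measure $\mu$, and we apply the answer to the equation
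\begin{equation}\label{E}
-\Delta_pu=g(u)+\mu\qquad\text{in }\Omega .
\end{equation}
For $0<T\le\infty$ the truncated Wolff potential of $\mu$ is
\[
\W^T[\mu](x)=\int_0^T\Big(\frac{\mu(B_t(x))}{t^{N-p}}\Big)^{\frac1{p-1}}\frac{dt}{t},\qquad \W=\W^\infty .
\]
Kilpel\"ainen and Mal\'y \cite{KM1,KM2} proved that a nonnegative $p$-superharmonic function $u$ in $B_{3R}(x)$ with $-\Delta_pu=\mu$ satisfies
\begin{equation}\label{KM}
K^{-1}\W^R[\mu](x)\le u(x)\le K\Big(\inf_{B_R(x)}u+\W^{2R}[\mu](x)\Big).
\end{equation}
We refer to \cite{TW,DuMi,KuMi} for other proofs and for extensions to gradients and to signed measures. From \eqref{KM}, Phuc and Verbitsky \cite{PV1,PV2} derived solvability criteria for \eqref{E} when $g$ is a power. Nguyen and V\'eron \cite{NV} considered the exponential reactions
\[
P_{l,a,\beta}(s)=e^{as^\beta}-\sum_{j=0}^{l-1}\frac{(as^\beta)^j}{j!},\qquad l\in\mathbb N^*,\ a>0,\ \beta\ge1 .
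\]
They proved existence when a fractional maximal potential of $\mu$ is small, and gave a different, capacitary, necessary condition. See \cite{MW} for Carnot groups.

In such arguments the constant $K$ ends up inside $g$. This is harmless for a power, but for an exponential it changes the value of $a$. The underlying difficulty is that \eqref{KM} concerns a single solution. If $v$ and $u$ correspond to the data $\nu$ and $\nu+\sigma$ in $\R^N$, it gives only $u\le Cv+C\W[\sigma]$. It does not show that $u(x)$ is close to $v(x)$ when $\W[\sigma](x)$ is small. For $p=2$ this follows from linearity. For the $k$-Hessian operator one can use the inequality $F_k[u+v]\ge F_k[u]+F_k[v]$ between $k$-convex functions, as in \cite{LMZ}. For $p\ne2$, sums of supersolutions need not be supersolutions, and $u-v$ solves a linear equation whose ellipticity $(|\nabla u|+|\nabla v|)^{p-2}$ may vanish or blow up. The stability results known to us are either qualitative, as in \cite{DMOP}, or expressed in norms. Our purpose is to prove a pointwise estimate for the difference. To our knowledge it is new even for smooth data.

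We work with operators $-\operatorname{div}\A(x,\nabla u)$, where $\A$ is a Carath\'eodory vector field such that, for some $\Lambda\ge1$, a.e.\ $x$, all $\xi\neq\xi'$ in $\R^N$ and all $t\ne0$,
\begin{equation}\label{A}
\begin{gathered}
\A(x,t\xi)=|t|^{p-2}t\,\A(x,\xi),\qquad|\A(x,\xi)|\le\Lambda|\xi|^{p-1},\\
(\A(x,\xi)-\A(x,\xi'))\cdot(\xi-\xi')\ge\Lambda^{-1}(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2 .
\end{gathered}
\end{equation}
The Riesz measure of an $\A$-superharmonic function $u$ is $\mu[u]=-\operatorname{div}\A(x,\nabla u)$. We write $a\wedge b=\min\{a,b\}$ and $B_r=B_r(0)$. Here is the main result.

\begin{theorem}\label{MT1}
Let $1<p<N$ and $\gamma>0$. There exist $C,\kappa>0$, depending only on $N,p,\Lambda,\gamma$, with the following property. If $u,v$ are nonnegative $\A$-superharmonic functions in $B_{2R}(x)$ with Riesz measures $\mu,\nu$, then for every $\eps\in(0,1]$,
\begin{equation}\label{main}
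u(x)\le(1+\eps)v(x)+\frac{C}{\eps^{\kappa}}\bigg[\Big(\avg{B_R(x)}(u-v)_+^\gamma dy\Big)^{\frac1\gamma}+\W^{2R}[(\mu-\nu)^+](x)\bigg].
\end{equation}
\end{theorem}

For $v=0$ this is the upper bound in \eqref{KM}, by the weak Harnack inequality. Both measures may charge sets of zero capacity.

In the whole space the estimate becomes a superposition principle. Let $\mathfrak M_p$ be the cone of nonnegative Radon measures on $\R^N$ such that $\W[\mu]<\infty$ a.e. A \emph{potential} of $\mu\in\mathfrak M_p$ is an $\A$-superharmonic function $u$ in $\R^N$ with $\mu[u]=\mu$ and $\inf_{\R^N} u=0$.

\begin{theorem}\label{MT2}
Each $\mu\in\mathfrak M_p$ has exactly one potential $\U[\mu]$, and $\U$ is nondecreasing. There exist $C,\kappa>0$ and $\theta\in(0,1)$, depending only on $N,p,\Lambda$, such that for all $\mu,\nu\in\mathfrak M_p$ and $\eps\in(0,1]$,
\begin{gather}
\U[\mu]\le(1+\eps)\U[\nu]+C\eps^{-\kappa}\W[(\mu-\nu)^+]\quad\text{in }\R^N,\label{G1}\\
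\U[\mu+\nu]^\theta\le\U[\mu]^\theta+\U[\nu]^\theta\quad\text{in }\R^N.\label{G2}
\end{gather}
Furthermore, at every point where $\W[\mu+\nu]$ is finite,
\begin{equation}\label{G3}
\big|\U[\mu]-\U[\nu]\big|\le C\,\W[|\mu-\nu|]^{\theta}\,\W[\mu+\nu]^{1-\theta}.
\end{equation}
\end{theorem}

Uniqueness is just the case $\mu=\nu$ of the estimate; for uniqueness under additional conditions on the measure or the solution, see \cite{PV3}. Inequality \eqref{G2} contrasts with the dependence on boundary data: for $p\neq2$, a finite union of null sets for the $p$-harmonic measure of a half-plane need not be null \cite{LMW}.

The next theorem describes how the Riesz measure determines the singularities and the discontinuities of a superharmonic function. Its first part is a nonlinear counterpart, with approximate limits, of Doob's internal limit theorem \cite[1.XI.4]{Do}.

\begin{theorem}\label{MT3}
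Let $u,v$ be $\A$-superharmonic in $\Omega$, with Riesz measures $\mu,\nu$.

\noindent{\bf 1.} At $\nu$-almost every point $x$ of $\{v=\infty\}$, the quotient $u/v$ has the approximate limit $\big(\frac{d\mu}{d\nu}(x)\big)^{1/(p-1)}$.

\noindent{\bf 2.} If $v$ is locally bounded and $\W^r[|\mu-\nu|]\to0$ locally uniformly as $r\to0$, then $u-v$ is continuous in $\Omega$.
\end{theorem}

We return to \eqref{E}. In the next two statements the operator is $\Delta_p$. The first one puts no upper bound on the growth of $g$. The loss inside $g$ between the sufficient and the necessary condition is a factor arbitrarily close to $1$. For powers, conditions of this form go back to \cite{BC,KV,PV1}.

\begin{theorem}\label{MT4}
Let $g:[0,\infty)\to[0,\infty)$ be continuous, with $s^{-m}g(s)$ nondecreasing for some $m>p-1$. Let $0\ne\mu\in\mathfrak M_p$, $U=\U[\mu]$, and let $\kappa$ be as in Theorem \ref{MT2}. There exists $c=c(N,p)>0$ such that, if
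\begin{equation}\label{suff}
\W\big[g((1+\eps)U)\big]\le c\,\eps^{1+\kappa}U\quad\text{in }\R^N
\end{equation}
for some $\eps\in(0,1]$, then the problem
\begin{equation}\label{PG}
-\Delta_pu=g(u)+\mu\quad\text{in }\mathcal D'(\R^N),\qquad\inf_{\R^N}u=0,
\end{equation}
has a $p$-superharmonic solution with $U\le u\le(1+\eps)U$.

Conversely, if \eqref{PG} has a $p$-superharmonic solution with $g(u)\in L^1_{loc}(\R^N)$, then $\W[g(U)]\le CU$ in $\R^N$, with $C=C(N,p,m)$.
\end{theorem}

For exponential reactions we obtain an exact threshold, which does not depend on the domain. If $\mu\ge0$ has compact support, we set
\[
a^*(\mu)=\sup\Big\{a\ge0:\ \sup_{x\in\R^N,\ 0<r\le1}r^{p-N}\int_{B_r(x)}e^{a\U[\mu]^\beta}dy<\infty\Big\}\in[0,\infty].
\]

\begin{theorem}\label{MT5}
Let $a>0$, $\beta\ge1$ and $l\in\mathbb N^*$. Assume either that $\Omega$ is a bounded domain, or that $\Omega=\R^N$ and $l\beta>\frac{N(p-1)}{N-p}$. Let $\mu\neq0$ be a nonnegative Radon measure with compact support in $\Omega$. If $a<a^*(\mu)$, then for all small $\lambda>0$ the equation
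\begin{equation}\label{PE}
-\Delta_pu=\lambda P_{l,a,\beta}(u)+\mu\qquad\text{in }\Omega
\end{equation}
has a nonnegative $p$-superharmonic solution with $P_{l,a,\beta}(u)\in L^1(\Omega)$. If $\Omega$ is bounded, it is a renormalized solution with zero boundary values. If $\Omega=\R^N$, its infimum is zero.

Conversely, if for some $\lambda>0$ equation \eqref{PE} has a nonnegative $p$-superharmonic solution with $P_{l,a,\beta}(u)\in L^1_{loc}(\Omega)$, then $a\le a^*(\mu)$.
\end{theorem}

\begin{remark}
For $p<2$ the estimate $\U[\mu]\le\U[\nu]+C\W[(\mu-\nu)^+]$ is false, as one sees by taking $\mu=(1+\delta)\nu$ and letting $\delta\to0$. We do not know whether it holds for $p>2$, and we do not decide the case $a=a^*(\mu)$ of Theorem \ref{MT5}. The sign of the measures is essential, although the upper bound in \eqref{KM} has a version for signed data. We show in Section \ref{S6} that for signed data \eqref{G3} can fail with every modulus of continuity.
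\end{remark}

The proof of Theorem \ref{MT1} has two parts. In Section \ref{S2} we run a De Giorgi iteration on the quotient $u/v$. It carries the information ``$u\le v$ on most of a ball'' to the ball of half the radius, at the price of multiplying $v$ by a factor close to $1$. These factors cannot be accumulated over infinitely many scales. In Section \ref{S3} we therefore restart the comparison every $L$ scales, after subtracting the infima of $u$ and $v$. Each restart costs a multiple of the increment of these infima over one scale. The increments form a telescoping sum, so a good choice of the restarting scales makes the total cost small.

\section{Estimates on quotients of superharmonic functions}\label{S2}

In this section $C$ and $c$ are positive constants depending on $N,p,\Lambda$ and on the fixed exponents. Constants written $C_*$ may also depend on the functions and sets involved, but never on the truncation level $k$. We put $\chi=\frac N{N-p}$ and write $\A(\xi)$ for $\A(x,\xi)$.

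We recall some standard facts from \cite[Chapters 3 and 7]{HKM} and \cite{KM1}. An $\A$-superharmonic function $u$ is lower semicontinuous and finite a.e. Its infimum on an open set equals its essential infimum. Each $u\wedge k$ is a weak supersolution in $W^{1,p}_{loc}$, and the gradient $\nabla u=\lim_k\nabla(u\wedge k)$ satisfies $|\nabla u|^{p-1}\in L^1_{loc}$. The identity $\int F\,d\mu[u]=\int\A(\nabla u)\cdot\nabla F\,dx$ holds for Lipschitz $F$ with compact support. For $t\ge0$ and $k\in\R$, the function $tu+k$ is $\A$-superharmonic with Riesz measure $t^{p-1}\mu[u]$. The same references contain the following estimates.

\begin{theorem}\label{known}
If $u\ge0$ is $\A$-superharmonic in $B_{2r}$ and $0<s<\chi(p-1)$, then
\begin{equation}\label{WH}
\Big(\avg{B_r}u^s\Big)^{\frac1s}+r\Big(\avg{B_r}|\nabla u|^{p-1}\Big)^{\frac1{p-1}}+\Big(\frac{\mu[u](B_r)}{r^{N-p}}\Big)^{\frac1{p-1}}\le C\inf_{B_r}u .
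\end{equation}
If $h\ge0$ is a weak subsolution in $B_{2r}$, then $\operatorname{ess\,sup}_{B_r}h\le C|B_{2r}|^{-1}\int_{B_{2r}}h$.
\end{theorem}

\begin{lemma}\label{basic}
Let $u\ge0$ be $\A$-superharmonic in $\Omega$, and let $k>0$.

\noindent{\bf 1.} If $K\subset\Omega$ is compact, then $\int_K|\nabla(u\wedge k)|^p\le C_*k$.

\noindent{\bf 2.} Let $u\ge1$ and $0<\alpha\le p-1$. If $0\le f\in W^{1,p}\cap L^\infty$ has compact support in $\Omega$, then
\begin{equation}\label{Hardy}
\int f^pu^{-1-\alpha}|\nabla u|^p\le C\int u^{p-1-\alpha}|\nabla f|^p .
\end{equation}
In particular $\ln u\in W^{1,p}_{loc}(\Omega)$.

\noindent{\bf 3.} If $B_{4r}\Subset\Omega$ and $\inf_{B_r}u\le k$, then
\begin{equation}\label{trunc}
\avg{B_r}|\nabla u|^{p-1}\le C\Big(\avg{B_{4r}}|\nabla(u\wedge k)|\Big)^{p-1}.
\end{equation}
\end{lemma}

\begin{proof}
For 1, test the supersolution $u\wedge k$ with $(k-u\wedge k)\zeta$, where $\zeta$ is a cut-off function equal to $1$ on $K$. The integral is then at most $\Lambda^2k\int|\nabla u|^{p-1}|\nabla\zeta|$. For 2, test with $f^p(u\wedge k)^{-\alpha}$, use H\"older's inequality and let $k\to\infty$.

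For 3, put $\ell=\inf_{B_r}u$ and $\ell'=\inf_{B_{2r}}u$. By \eqref{WH} for $u-\ell'$, the left side of \eqref{trunc} is at most $C((\ell-\ell')/r)^{p-1}$. The subsolution $(\ell-u)_+$ vanishes on $B_r$. Theorem \ref{known} and Poincar\'e's inequality therefore give
\[
\ell-\ell'\le C\avg{B_{4r}}(\ell-u)_+\le Cr\avg{B_{4r}}|\nabla(u\wedge k)|.\qedhere
\]
\end{proof}

We want to test the equations with functions of $u/v$, as is classical for finite energy solutions (see \cite{DS}). For general measures this needs a justification. We average the test function over balls of variable radius. This is in the spirit of the Lipschitz truncation method, which was used for measure data in \cite{DHM}.

\begin{lemma}\label{test}
Let $u,v\ge0$ be $\A$-superharmonic in $\Omega$, and set $O_k=\{u+v>k\}$ and $Z_k=\Omega\setminus O_k$. Let $0\le F\in W^{1,p}\cap L^\infty$ have compact support in $\Omega$. For every large $k$ there are Lipschitz functions $F_i$ with compact support in $\Omega$ such that $0\le F_i\le\|F\|_\infty$, $F_i\to F$ a.e.\ in $Z_k$, and, for both $z=u$ and $z=v$,
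\[
\limsup_{i\to\infty}\Big|\int F_i\,d\mu[z]-\int_{Z_k}\A(\nabla z)\cdot\nabla F\Big|\le C_*\Big(k^{p-1}\int_{O_k}|\nabla F|^p\Big)^{\frac1p}.
\]
\end{lemma}

\begin{proof}
Extend $F$ by zero, and fix a compact neighbourhood $K\subset\Omega$ of $\supp F$. Put
\[
\rho(x)=\frac1i+\frac12\dist(x,Z_k),\qquad F_i(x)=\avg{B_1}F(x+\rho(x)e)\,de .
\]
Each $F_i$ is Lipschitz, because $F$ is bounded, $\rho$ is Lipschitz and $\rho\ge1/i$. Clearly $F_i\to F$ a.e.\ in $Z_k$. The increasing union of the sets $Z_k$ is dense in $\Omega$. Hence, for $k$ and $i$ large, $B_{8\rho(y)}(y)\subset K$ for all $y\in\supp F$. If $|x-y|<\rho(x)$, then $\frac23\rho(y)\le\rho(x)\le2\rho(y)$. In particular $\supp F_i\subset K$.

Let $X=\A(\nabla z)$. Differentiating $F_i$ and using Fubini's theorem, we get $\int F_i\,d\mu[z]=\int X_i\cdot\nabla F$, where for $y\in\supp F$,
\[
X_i(y)=\int_{\{x:\,|x-y|<\rho(x)\}}\Big(X(x)+\big(X(x)\cdot\nabla\rho(x)\big)\frac{y-x}{\rho(x)}\Big)\frac{dx}{|B_{\rho(x)}|}.
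\]
Thus $|X_i(y)|$ is at most $C$ times the mean of $|X|$ over $B_{2\rho(y)}(y)$. This ball meets $Z_k$, so \eqref{trunc} applies to it. We obtain $|X_i|\le CH^{p-1}$, where $H$ is the Hardy--Littlewood maximal function of $\one_K|\nabla(z\wedge k)|$. By Lemma \ref{basic}, $\int H^p\le C_*k$. H\"older's inequality now bounds $|\int_{O_k}X_i\cdot\nabla F|$ by the right side of the claimed inequality.

On $Z_k$ we have $\rho=1/i$, and $\nabla\rho=0$ a.e. Hence, for $y\in Z_k\cap\supp F$,
\[
\Big|X_i(y)-\avg{B_{1/i}(y)}\one_{Z_k}X\Big|\le C\avg{B_{2/i}(y)}\one_{O_k}|X| .
\]
By Lebesgue's differentiation theorem, $X_i\to X$ a.e.\ on this set. Since $H^{p-1}|\nabla F|$ is integrable, $\int_{Z_k}X_i\cdot\nabla F\to\int_{Z_k}X\cdot\nabla F$.
\end{proof}

For $\A$-superharmonic functions $u,v\ge1$ we use the notation
\[
w=\frac uv,\qquad\sigma=(\mu[u]-\mu[v])^+,\qquad\D=\big(\A(\nabla u)-\A(w\nabla v)\big)\cdot(\nabla u-w\nabla v)\ge0 .
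\]
Note that $v\nabla w=\nabla u-w\nabla v$. For $0<\lambda\le1$ we have
\begin{equation}\label{mono}
v^p|\nabla w|^p\le\Lambda\lambda^{-1}\D+\lambda^p(|\nabla u|+w|\nabla v|)^p .
\end{equation}
Indeed, either $v|\nabla w|\le\lambda(|\nabla u|+w|\nabla v|)$, or \eqref{A} gives $\D\ge\Lambda^{-1}\lambda^{(2-p)_+}v^p|\nabla w|^p$.

\begin{theorem}\label{energy}
Let $u,v\ge1$ be $\A$-superharmonic in $\Omega$. Let $\psi:\R\to[0,1]$ be nondecreasing, Lipschitz and piecewise $C^1$, zero on $(-\infty,1]$ and constant on $[2,\infty)$. If $\zeta\in C^1_c(\Omega)$ and $0\le\zeta\le1$, then
\begin{equation}\label{en}
\int\zeta\,\psi'(w)\frac{\D}{v}\le\sigma(\Omega)+C\int\psi(w)\big(|\nabla u|^{p-1}+|\nabla v|^{p-1}\big)|\nabla\zeta| .
\end{equation}
\end{theorem}

\begin{proof}
After shrinking $\Omega$ we may assume $\sigma(\Omega)<\infty$. Put $\Psi(s)=\int_1^st^{p-1}\psi'(t)\,dt$, so that $\psi\le\Psi\le2^{p-1}\psi$. The functions $F=\zeta\psi(w)$ and $G=\zeta(\Psi-\psi)(w)$ are nonnegative and bounded. They belong to $W^{1,p}$ because $\ln w\in W^{1,p}_{loc}$. By homogeneity,
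\begin{multline*}
(\A(\nabla u)-\A(\nabla v))\cdot\nabla F-\A(\nabla v)\cdot\nabla G\\
=\zeta\psi'(w)\frac\D v+\big(\psi(w)\A(\nabla u)-\Psi(w)\A(\nabla v)\big)\cdot\nabla\zeta .
\end{multline*}
The approximations given by Lemma \ref{test} satisfy $\int F_i\,d(\mu[u]-\mu[v])\le\sigma(\Omega)$ and $\int G_i\,d\mu[v]\ge0$. Let $I<\infty$ be the right side of \eqref{en}, and let $S=\{1<w<2\}$ and $K=\supp\zeta$. For large $k$ we obtain
\begin{equation}\label{enk}
\int_{Z_k}\zeta\psi'(w)\frac\D v\le I+C_*e(k)^{\frac1p},\qquad e(k)=k^{p-1}\int_{O_k\cap K}\big(1+\one_S|\nabla w|^p\big).
\end{equation}
It remains to prove that $e(k)\to0$.

Since $(u+v)^{p-1}$ is locally integrable, $k^{p-1}|O_k\cap K|\to0$. Splitting $O_k$ into the sets $\{2^jk<u+v\le2^{j+1}k\}$ and using Lemma \ref{basic}, we get
\begin{equation}\label{dyad}
k^{p-1}\int_{O_k\cap K}\frac{|\nabla u|^p+|\nabla v|^p}{(u+v)^p}\le C_*\sum_{j\ge0}2^{j(1-p)}\le C_* .
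\end{equation}
On $S$ we have $v\ge(u+v)/3$, so $e(k)$ is bounded. This holds for every choice of $\zeta$. Thus \eqref{enk} with $\psi(s)=(s-1)_+\wedge1$ shows that $\one_S\D/v\in L^1_{loc}(\Omega)$. By \eqref{mono} and \eqref{dyad},
\[
k^{p-1}\int_{O_k\cap K\cap S}|\nabla w|^p\le\frac C\lambda\int_{O_k\cap K\cap S}\frac\D v+C_*\lambda^p ,
\]
with $C_*$ independent of $\lambda$. We let $k\to\infty$ and then $\lambda\to0$.
\end{proof}

From now on $\alpha\in(0,p-1)$ and $q\in(p-1,\chi(p-1))$ are fixed by
\[
q=(1+\alpha)(p-1)=\chi(p-1-\alpha).
\]
The right side of \eqref{en} contains the gradients of $u$ and $v$ separately. The point of the next lemma is that \eqref{Hardy} allows us to absorb them.

\begin{lemma}\label{DG}
There exists $c>0$ such that, if $u,v\ge1$ are $\A$-superharmonic in $B_1$, $0<\eta\le1$ and $\int_{B_1\cap\{u>v\}}u^q\le c\,\eta^{pN}$, then
\[
\big|B_{1/2}\cap\{u>(1+\eta)v\}\big|\le\sigma(B_1).
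\]
\end{lemma}

\begin{proof}
Put $Y(t,r)=\int_{B_r\cap\{w>t\}}u^q$.

\emph{Step 1.} We claim that for $1\le t<t+\delta\le2$ and $\frac12\le r'<r\le1$,
\begin{equation}\label{rec}
Y(t+\delta,r')^{1/\chi}\le C\delta^{-p^2}\big((r-r')^{-p}Y(t,r)+\sigma(B_1)\big).
\end{equation}
Take $\zeta\in C_c^1(B_r)$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{r'}$ and $|\nabla\zeta|\le M:=2/(r-r')$. Write $Y=Y(t,r)$ and $S=\{t<w<t+\delta\}$, and set
\[
\varphi=\frac{(w-t)_+}\delta\wedge1,\qquad f=\zeta\varphi^{p+1},\qquad X=\int u^{p-1-\alpha}|\nabla f|^p,\qquad\Gamma=\frac{|\nabla u|^p+|\nabla v|^p}{u^{1+\alpha}} .
\]
We have $v\le u\le2v$ on $S$, so $X$ is finite by \eqref{Hardy} for smooth cut-off functions. Since $v\le u$ on $\{f>0\}$, inequality \eqref{Hardy} for $u$ and for $v$ gives
\begin{equation}\label{H2}
\int f^p\,\Gamma\le CX .
\end{equation}
Apply Theorem \ref{energy} with the cut-off function $\zeta^p$ and with $\psi(w)=\varphi^{p^2}$. As $\zeta^{p-1}\varphi^{p^2}\le f^{p-1}$, H\"older's inequality and \eqref{H2} yield
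\begin{equation}\label{H3}
\frac1\delta\int_S\zeta^p\varphi^{p^2-1}\frac\D v\le\sigma(B_1)+CMX^{\frac{p-1}p}Y^{\frac1p}.
\end{equation}
On the other hand, by the definition of $f$,
\[
X\le CM^pY+C\delta^{-p}\int_S\zeta^p\varphi^{p^2}u^{-1-\alpha}v^p|\nabla w|^p .
\]
At each point of $S$ we use \eqref{mono} with $\lambda=\lambda_0\delta\varphi$, where $0<\lambda_0\le1$. Since $u^{-1-\alpha}\le1/v$ on $S$, this gives
\[
X\le CM^pY+C\lambda_0^{-1}\delta^{-p-1}\int_S\zeta^p\varphi^{p^2-1}\frac\D v+C\lambda_0^p\int f^p\,\Gamma .
\]
By \eqref{H2} the last term is at most $X/2$ for a suitable $\lambda_0=\lambda_0(N,p,\Lambda)$. Then \eqref{H3} and Young's inequality give $X\le C\delta^{-p^2}(M^pY+\sigma(B_1))$.

By \eqref{H2} again, $\int|\nabla(f\,(u\wedge k)^{(p-1-\alpha)/p})|^p\le CX$ for all $k\ge1$. Sobolev's inequality gives $(\int f^{p\chi}u^q)^{1/\chi}\le CX$, and \eqref{rec} follows.

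\emph{Step 2.} Let $Y_i=Y\big(1+\eta(1-2^{-i}),\frac12(1+2^{-i})\big)$. The measure to be estimated is at most $Y_i$ for every $i$. We are done if $Y_i\le\sigma(B_1)$ for some $i$. Otherwise \eqref{rec} gives
\[
Y_{i+1}\le C\eta^{-p^2\chi}\,2^{i(p^2+p)\chi}\,Y_i^\chi\qquad\text{for all }i\ge0 .
\]
By the usual lemma on fast geometric convergence, $Y_i\to0$ provided that $Y_0\le c\,\eta^{p^2\chi/(\chi-1)}=c\,\eta^{pN}$.
\end{proof}

\begin{theorem}\label{step}
There exist $c_0\in(0,\frac14]$ and $\kappa_0\ge1$, depending on $N,p,\Lambda$, with the following property. Let $u,v\ge0$ be $\A$-superharmonic in $B_{2r}$, let $\sigma=(\mu[u]-\mu[v])^+$ and $0<\eta\le1$. If
$|B_r\cap\{u>v\}|\le c_0\eta^{\kappa_0}|B_r|$, then
\[
\big|B_{r/2}\cap\{u>(1+\eta)v+s\}\big|\le\frac{r^p\sigma(B_r)}{s^{p-1}}\qquad\text{for all }s>0 .
\]
\end{theorem}

\begin{proof}
Conditions \eqref{A} are invariant under dilations, so we take $r=1$. Put $h=s+\inf_{B_1}u$, $\tilde u=1+u/h$ and $\tilde v=1+v/h$. Fix $q_1\in(q,\chi(p-1))$. By \eqref{WH}, $\int_{B_1}\tilde u^{q_1}\le C$, and therefore
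\[
\int_{B_1\cap\{\tilde u>\tilde v\}}\tilde u^q\le C|B_1\cap\{u>v\}|^{1-q/q_1}.
\]
If $\kappa_0=pN/(1-q/q_1)$ and $c_0$ is small, Lemma \ref{DG} applies to $\tilde u,\tilde v$ with $\eta/3$ in place of $\eta$. Outside a subset of $B_{1/2}$ of measure at most $h^{1-p}\sigma(B_1)\le s^{1-p}\sigma(B_1)$, both functions are finite and
\[
u\le\Big(1+\frac\eta3\Big)v+\frac\eta3h\le\Big(1+\frac\eta3\Big)v+\frac\eta3(u+s).
\]
This implies $u\le(1+\eta)v+s$.
\end{proof}

\section{Wolff potential estimates for differences}\label{S3}

We first prove a form of Theorem \ref{MT1} which holds at every scale. It remains meaningful at the points where $v$ is infinite.

\begin{theorem}\label{dens}
Under the assumptions of Theorem \ref{MT1}, put $\sigma=(\mu-\nu)^+$ and $E=\big(|B_R|^{-1}\int_{B_R(x)}(u-v)_+^\gamma\big)^{1/\gamma}$. Let $\eps\in(0,1]$ and $r=2^{-n}R$, where $n\ge0$ is an integer. Then
\[
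u(y)\le(1+\eps)v(y)+\frac C{\eps^\kappa}\bigg[E+\int_r^{2R}\Big(\frac{\sigma(B_\rho(x))}{\rho^{N-p}}\Big)^{\frac1{p-1}}\frac{d\rho}\rho\bigg]
\]
for all $y\in B_r(x)$ outside a set of measure at most $\frac\eps4|B_r|$. Here $C,\kappa$ depend only on $N,p,\Lambda,\gamma$.
\end{theorem}

\begin{proof}
We may assume $E<\infty$. For $j\ge-1$ put $r_j=2^{-j}R$, $B^j=B_{r_j}(x)$, $a_j=\inf_{B^j}u$ and $b_j=\inf_{B^j}v$. For $j\ge0$ put
\[
\omega_j=(a_j-a_{j-1})+(b_j-b_{j-1})\ge0 .
\]
Let $\delta=\eps/8$ and $t=e^{2\delta}\le1+3\delta$. Apply \eqref{WH} with $s=p-1$ to $u-a_{i-1}$ and $v-b_{i-1}$. By Chebyshev's inequality there is $T=C\delta^{-\kappa_0/(p-1)}\ge1$ such that, for all $i\ge0$,
\begin{equation}\label{cheb}
|B^i\cap\{u>a_{i-1}+T\omega_i\}|+|B^i\cap\{v>b_{i-1}+T\omega_i\}|\le c_0\delta^{\kappa_0}|B^i| .
\end{equation}
We then choose, in this order,
\[
L=\Big\lceil\frac{4T}\delta\Big\rceil,\qquad\eta=\frac\delta L,\qquad\tau=c_0\eta^{\kappa_0},\qquad s_j=\Big(\frac{r_j^p\,\sigma(B^j)}{\tau|B^{j+1}|}\Big)^{\frac1{p-1}},
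\]
and we put $S_{i,j}=s_i+\dots+s_{j-1}$. Note that $\tau\le\eps/4$, and that $1/\tau$ is bounded by a constant times a fixed power of $1/\eps$.

Write $f\preceq_jh$ if $|B^j\cap\{f>h\}|\le\tau|B^j|$. Suppose that $\bar u,V\ge0$ are $\A$-superharmonic in $B^{j-1}$, with $\mu[\bar u]=\mu$ and $\mu[V]\ge\nu$. Theorem \ref{step} with $s=s_j$, or with $s\to0$ if $s_j=0$, gives
\begin{equation}\label{prop}
\bar u\preceq_jV\quad\Longrightarrow\quad\bar u\preceq_{j+1}(1+\eta)V+s_j .
\end{equation}
The function $(1+\eta)V+s_j$ again has Riesz measure at least $\nu$, so \eqref{prop} can be iterated. Let $z_j$ be the smallest real number such that $u\preceq_jtv+z_j$.

\emph{Step 1: the first $L$ scales.} By Chebyshev's inequality, $u\preceq_0v+k_0$ with $k_0=\tau^{-1/\gamma}E$. We iterate \eqref{prop} and use $(1+\eta)^L\le t$. This gives
\begin{equation}\label{first}
z_j\le t(k_0+S_{0,j})\qquad\text{for }0\le j\le L .
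\end{equation}

\emph{Step 2: restarting at the scale $i\ge1$.} The functions $\bar u=u-a_{i-1}$ and $V=v-b_{i-1}+T\omega_i$ are nonnegative in $B^{i-1}$. By \eqref{cheb}, they satisfy the hypothesis of Theorem \ref{step} in $B^i$ with $\delta$ in place of $\eta$. Hence $\bar u\preceq_{i+1}(1+\delta)V+s_i$. It is essential here that the density $\tau$ is reached with a constant $T$ which does not depend on $L$. Iterating \eqref{prop}, we get $\bar u\preceq_jt(V+S_{i,j})$ for $i<j\le i+L$. Therefore
\[
z_j\le a_{i-1}-tb_{i-1}+tT\omega_i+tS_{i,j}.
\]
By \eqref{cheb} and the definition of $z_i$, some $y\in B^i$ satisfies both $v(y)\le b_{i-1}+T\omega_i$ and $u(y)\le tv(y)+z_i$. Thus $a_{i-1}-tb_{i-1}\le z_i+tT\omega_i$. Since $t\le2$, we conclude that
\begin{equation}\label{block}
z_j\le z_i+4T\omega_i+tS_{i,j}\qquad\text{for }1\le i<j\le i+L .
\end{equation}

\emph{Step 3: choice of the restarting scales.} Let $n>L$. Since $\sum_{i=1}^{n-1}\omega_i\le a_n+b_n$, there is $i_0\in\{1,\dots,L\}$ such that
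\[
\sum_{1\le i<n,\ i\equiv i_0\ (\mathrm{mod}\,L)}\omega_i\le\frac{a_n+b_n}L .
\]
We use \eqref{first} with $j=i_0$, and then \eqref{block} along $i_0,i_0+L,i_0+2L,\dots$, the last block ending at $n$. By the choice of $L$,
\[
z_n\le t(k_0+S_{0,n})+\delta(a_n+b_n).
\]
For $n\le L$ this holds by \eqref{first}. On $B^n$ we have $a_n+b_n\le u+v$. Hence, outside a subset of $B^n$ of measure at most $\tau|B^n|$,
\[
(1-\delta)u\le(t+\delta)v+t(k_0+S_{0,n}).
\]
Finally $(t+\delta)/(1-\delta)\le1+\eps$, and $s_j$ is at most $C\tau^{-1/(p-1)}$ times the part of the Wolff integral of $\sigma$ over $(r_j,2r_j)$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
We may assume $v(x)<\infty$, and we keep the notation above. By lower semicontinuity, $a_n\to u(x)$ and $b_n\to v(x)$. By \eqref{WH}, $v\le b_{n-1}+C(b_n-b_{n-1})$ on at least half of $B^n$. This set contains a point $y$ at which the inequality of Theorem \ref{dens} holds. Since $a_n\le u(y)$,
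\[
a_n\le(1+\eps)\big(b_{n-1}+C(b_n-b_{n-1})\big)+C\eps^{-\kappa}\big(E+\W^{2R}[\sigma](x)\big).
\]
We let $n\to\infty$.
\end{proof}

We recall the following result of Phuc and Verbitsky \cite{PV1,PV2,PV3}, which rests on \eqref{KM}.

\begin{theorem}\label{PV}
Every $\mu\in\mathfrak M_p$ has a potential. There is $K=K(N,p,\Lambda)$ such that every $\A$-superharmonic function $u$ in $\R^N$ with infimum zero satisfies $K^{-1}\W[\mu[u]]\le u\le K\W[\mu[u]]$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{MT2}]
Let $u,v$ be any potentials of $\mu,\nu$. We use \eqref{main} with $\gamma=p-1$. By \eqref{WH} the mean value term is at most $C\inf_{B_R(x)}u$, which tends to $0$ as $R\to\infty$. This proves \eqref{G1} for $u$ and $v$. If $\mu\le\nu$, letting $\eps\to0$ gives $u\le v$. Hence $\U$ is well defined and nondecreasing.

Fix a point, and let $A=\U[\mu]$ and $B=\U[\nu]$ at that point. To prove \eqref{G2} we may assume $0<B\le A<\infty$. Put $b=B/A$ and $\eps=b^{1/(1+\kappa)}$. By \eqref{G1} and Theorem \ref{PV},
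\[
\U[\mu+\nu]\le(1+\eps)A+CK\eps^{-\kappa}B=A\big(1+C_1b^{\frac1{1+\kappa}}\big),\qquad C_1=1+CK .
\]
Take $\theta=\frac1{1+\kappa}\wedge\frac1{C_1}$. The last factor is at most $1+b^\theta/\theta\le(1+b^\theta)^{1/\theta}$, which gives \eqref{G2}.

Since $\mu\le\nu+|\mu-\nu|$ and $\nu\le\mu+|\mu-\nu|$, it follows that $|\U[\mu]^\theta-\U[\nu]^\theta|\le\U[|\mu-\nu|]^\theta$ wherever the potentials are finite. The mean value theorem and Theorem \ref{PV} give \eqref{G3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT3}]
We take $\gamma=p-1$ throughout.

{\bf 1.} By the Lebesgue--Besicovitch theorem, for $\nu$-a.e.\ $x$ the number $\lambda=(\frac{d\mu}{d\nu}(x))^{1/(p-1)}$ is finite and
\[
|\mu-\lambda^{p-1}\nu|(B_\rho(x))=o\big(\nu(B_\rho(x))\big)\qquad\text{as }\rho\to0 .
\]
Fix such a point with $v(x)=\infty$. Then $b(\rho)=\inf_{B_\rho(x)}v\to\infty$ as $\rho\to0$. Adding constants to $u$ and $v$ does not affect the assertion, so we assume $u,v\ge0$ in $B_{4R}(x)\Subset\Omega$. By \eqref{WH} for $v-b(2\rho)$,
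\[
\int_r^{2R}\Big(\frac{\nu(B_\rho(x))}{\rho^{N-p}}\Big)^{\frac1{p-1}}\frac{d\rho}\rho\le C\int_r^{2R}\big(b(\rho)-b(2\rho)\big)\frac{d\rho}\rho\le Cb(r).
\]
The same integral for $|\mu-\lambda^{p-1}\nu|$ is therefore $o(b(r))$. Apply Theorem \ref{dens} to the pairs $(u,\lambda v)$ and $(\lambda v,u)$. For fixed $\eps$ and small $r=2^{-n}R$ we get
\[
u\le(1+\eps)\lambda v+\eps v\qquad\text{and}\qquad\lambda v\le(1+\eps)u+\eps v
\]
outside a subset of $B_r(x)$ of measure at most $\eps|B_r|$. Since $\eps$ is arbitrary, $u/v$ has the approximate limit $\lambda$.

{\bf 2.} By Theorem \ref{MT1}, $u$ is locally bounded. Fix $x_0\in\Omega$, and let $M$ bound $|u|$ and $|v|$ near $x_0$. Put $\bar u=u-\inf_{B_{4R}(x_0)}u$ and $\bar v=v-\inf_{B_{4R}(x_0)}v$. By \eqref{WH} and lower semicontinuity, the means of $\bar u^{p-1}$ and $\bar v^{p-1}$ over $B_{2R}(x_0)$ tend to $0$ with $R$. Theorem \ref{MT1} for $(\bar u,\bar v)$ and $(\bar v,\bar u)$ gives
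\[
\limsup_{R\to0}\ \sup_{B_R(x_0)}|\bar u-\bar v|\le2M\eps
\]
for every $\eps$. Hence the oscillation of $u-v$ over $B_R(x_0)$ tends to $0$.
\end{proof}

\section{Quasilinear equations with reaction in $\R^N$}

In the rest of the article $\A(\xi)=|\xi|^{p-2}\xi$. We use the weak continuity theorem of Trudinger and Wang \cite{TW}: if nonnegative $p$-superharmonic functions $u_n$ converge a.e.\ to a $p$-superharmonic function $u$, then $\mu[u_n]\to\mu[u]$ weakly. We also need an inequality of Kato type.

\begin{lemma}\label{kato}
Let $u,V\ge0$ be $p$-superharmonic in $\R^N$, with $\mu[u]\ge f\,dx$ and $f\ge0$. Then $\mu[u\wedge V]\ge\one_{\{u<V\}}f\,dx$.
\end{lemma}

\begin{proof}
Let $0\le\varphi\in C_c^\infty(\R^N)$, $V_n=V\wedge n$ and $\vartheta=\big((V_n-u)_+/\delta\big)\wedge1$. The function $F=\varphi\vartheta$ belongs to $W^{1,p}$ and vanishes where $u\ge n$. Lemma \ref{test}, with $v=u$ and a large $k>2n$, gives $\int\A(\nabla u)\cdot\nabla F\ge\int fF$. Also $\int\A(\nabla V_n)\cdot\nabla(\varphi(1-\vartheta))\ge0$. We add these inequalities and use $(\A(\nabla V_n)-\A(\nabla u))\cdot\nabla\vartheta\ge0$. The result is
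\[
\int\big(\vartheta\A(\nabla u)+(1-\vartheta)\A(\nabla V_n)\big)\cdot\nabla\varphi\ge\int f\varphi\vartheta .
\]
We let $\delta\to0$ and then $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT4}]
Put $u_0=U$ and $u_{n+1}=\U[g(u_n)+\mu]$. Suppose that $u_n\le(1+\eps)U$. By \eqref{suff}, $g(u_n)+\mu\in\mathfrak M_p$. By \eqref{G1} with $\eps/2$,
\[
u_{n+1}\le\Big(1+\frac\eps2\Big)U+C2^\kappa c\,\eps\,U\le(1+\eps)U,
\]
provided that $c$ is small. The sequence is thus well defined, and it is nondecreasing because $\U$ and $g$ are. Its limit $u$ is $p$-superharmonic and satisfies $U\le u\le(1+\eps)U$. Moreover $g(u_n)\to g(u)$ in $L^1_{loc}$. By weak continuity $u$ solves \eqref{PG}.

Conversely, let $u$ be a solution. Then $u\ge U>0$ by Theorems \ref{PV} and \ref{MT2}. The sets $E_j=\{2^jU\le u<2^{j+1}U\}$, $j\ge0$, cover almost all of $\R^N$, and $g(u)\ge2^{jm}g(U)$ on $E_j$. By Lemma \ref{kato}, and by Theorem \ref{PV} applied to $u\wedge2^{j+1}U$,
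\[
\W[\one_{E_j}g(U)]\le2K\,2^{-j\left(\frac m{p-1}-1\right)}U .
\]
The map $\omega\mapsto\W[\omega]^{1\wedge(p-1)}$ is countably subadditive. Summing over $j$ gives $\W[g(U)]\le CU$.
\end{proof}

\section{The threshold for exponential reactions}

Let $\Omega$ be a bounded domain and $\omega$ a finite nonnegative measure in $\Omega$. We refer to \cite{DMOP} for the definition of a renormalized solution of $-\Delta_pu=\omega$ with zero boundary values. We need the following facts from \cite{DMOP,PV1,PV2}; compare \cite[Section 3]{NV}.
\begin{itemize}
\item[(a)] Such solutions exist. Each has a nonnegative $p$-superharmonic representative, and satisfies $u\le C\W^{2\diam\Omega}[\omega]$ and $\int_\Omega u^{p-1}\le C(N,p,\Omega)\,\omega(\Omega)$.
\item[(b)] If $u$ is a solution for $\omega$ and $\omega'\ge\omega$ is finite, there is a solution $u'\ge u$ for $\omega'$.
\item[(c)] If $f_n\to f$ in $L^1(\Omega)$, solutions for $f_n+\omega$ converge a.e., along a subsequence, to a solution for $f+\omega$.
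\end{itemize}

\begin{proof}[Proof of Theorem \ref{MT5}]
Write $P=P_{l,a,\beta}$ and $U=\U[\mu]$. We take $\gamma=p-1$, and constants may now depend on the data. By Theorem \ref{PV}, $U$ is bounded at positive distance from $\supp\mu$. Also $U\ge c(1+|x|)^{-\frac{N-p}{p-1}}$, with a matching upper bound for large $|x|$.

Assume $a<a^*(\mu)$, and choose $\eps\in(0,1]$ and $a_1,a_2$ with $a(1+\eps)^\beta<a_1<a_2<a^*(\mu)$. By Jensen's inequality, $\int_{B_r(x)}e^{a_1U^\beta}\le Cr^{N-pa_1/a_2}$ for $r\le1$. Hence
\begin{equation}\label{bdd}
\W^T\big[e^{a_1U^\beta}\big]\ \text{ is bounded in }\R^N\text{ for every }T<\infty .
\end{equation}

\emph{Case 1: $\Omega=\R^N$.} The function $f=P((1+\eps)U)$ is at most $e^{a_1U^\beta}$. For large $|x|$ it is at most $C|x|^{-N'}$, where $N'=l\beta\frac{N-p}{p-1}>N$. Thus $f\in L^1(\R^N)$, and $\W[f]$ is bounded by \eqref{bdd}. Splitting the Wolff integral at $|x|/2$, we find $\W[f](x)\le C|x|^{-\frac{N-p}{p-1}}$ for large $|x|$. Therefore $\W[\lambda f]\le C\lambda^{\frac1{p-1}}U$ in $\R^N$. For small $\lambda$, Theorem \ref{MT4} applies with $g=\lambda P$ and $m=l\beta$.

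\emph{Case 2: $\Omega$ is bounded.} Let $T=2\diam\Omega$ and $d=\dist(\supp\mu,\partial\Omega)$. We claim that there is $C_1$ with the following property: if $f\ge0$ in $\Omega$ and $\W^T[f]\le1$, then every renormalized solution for $f+\mu$ satisfies
\begin{equation}\label{claim}
u\le(1+\eps)U+C_1\qquad\text{in }\Omega .
\end{equation}
Indeed, $\int_\Omega f\le C$, so $\int_\Omega u^{p-1}\le C$ by (a). If $\dist(x,\supp\mu)\ge d/2$, then $u(x)\le C$, again by (a). Otherwise $B_{d/2}(x)\subset\Omega$, and \eqref{claim} follows from Theorem \ref{MT1} with $v=U$ and $R=d/4$.

The function $h=\one_\Omega P((1+\eps)U+C_1)$ is at most $Ce^{a_1U^\beta}$. By \eqref{bdd}, $\W^T[\lambda h]\le1$ for small $\lambda$. Let $u_0$ be a solution for $\mu$. By (b) and \eqref{claim} we can choose inductively solutions $u_{n+1}\ge u_n$ for $\lambda P(u_n)+\mu$, all of which satisfy \eqref{claim}. Let $u$ be their limit. Since $P(u_n)\le h$, we have $P(u_n)\to P(u)$ in $L^1(\Omega)$. By (c), $u$ is the required solution.

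Conversely, let $u$ solve \eqref{PE} for some $\lambda>0$. Choose $d\in(0,1)$ such that the closed $4d$-neighbourhood of $\supp\mu$ lies in $\Omega$. Let $\dist(x,\supp\mu)\le d$ and $r\le d/2$, and put $\ell=\inf_{B_r(x)}u$. By \eqref{WH},
\[
\lambda P(\ell)|B_r|\le\lambda\int_{B_r(x)}P(u)\le Cr^{N-p}\ell^{p-1}.
\]
It follows first that $\ell\le C\ln(1/r)$, and then that
\[
\int_{B_r(x)}e^{au^\beta}\le Cr^{N-p}\big(\ln(1/r)\big)^{p-1}.
\]
Let $0<a'<a''<a$. Jensen's inequality gives $\int_{B_r(x)}e^{a''u^\beta}\le Cr^{N-p}$. Choose $\eps$ with $a'(1+\eps)^\beta<a''$. Since $\mu\le\mu[u]$, Theorem \ref{MT1} gives $U\le(1+\eps)u+C$ in the $2d$-neighbourhood of $\supp\mu$. Hence $\int_{B_r(x)}e^{a'U^\beta}\le Cr^{N-p}$. For the other centres $x$ this bound holds because $U$ is uniformly bounded on $B_r(x)$. For $d/2<r\le1$ it follows by covering. Thus $a'\le a^*(\mu)$ for all $a'<a$.
\end{proof}

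\noindent{\bf Application.} Let $p\in\{2,\dots,N-1\}$ and $\beta=1$, and write $x=(x',x'')\in\R^p\times\R^{N-p}$. Let $\mu=\phi\,\mathcal H^{N-p}$ on $\Sigma=\{x'=0\}$, where $0\le\phi\in C_c(\Sigma)$ and $\phi\not\equiv0$. Then
\[
a^*(\mu)=p\,\Big(\frac{|S^{p-1}|}{\max\phi}\Big)^{\frac1{p-1}}.
\]
Indeed, $-\ln|x'|$ is $p$-superharmonic, with Riesz measure $|S^{p-1}|\mathcal H^{N-p}$ on $\Sigma$. Put $b=(\max\phi/|S^{p-1}|)^{1/(p-1)}$. Theorem \ref{MT1} gives $\U[\mu]\le-(1+\eps)b\ln|x'|+C$ on bounded sets. It also gives $\U[\mu]\ge-(1-\eps)b\ln|x'|-C$ near a maximum point of $\phi$. The function $|x'|^{-s}$ has integral at most $Cr^{N-s}$ over balls of radius $r$ if $0\le s<p$, and it is not locally integrable if $s\ge p$. Hence $a^*(\mu)=p/b$. For $p=2$ the existence condition reads $a\max\phi<4\pi$, with the constant of Brezis and Merle \cite{BM}.

\section{Signed measures}\label{S6}

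For bounded data with compact support and of any sign, the equation has a unique solution in the homogeneous Sobolev space $\dot W^{1,p}(\R^N)$, and this solution is $C^1$. We show that \eqref{G3} does not extend to such data. A signed datum can create a thin channel of high conductivity, which carries a distant perturbation to the point under consideration. Thin regions of high conductivity are a known source of irregularity for linear degenerate equations; see \cite{FSS}.

\begin{theorem}\label{signed}
Let $p>2$ and $N>p+5+\frac4{p-2}$. There exist constants $c,C>0$, points $x_n$, and bounded compactly supported functions $\nu_n$ and $\sigma_n\ge0$, such that the solutions $v_n,u_n\in\dot W^{1,p}(\R^N)$ of $-\Delta_pv_n=\nu_n$ and $-\Delta_pu_n=\nu_n+\sigma_n$ satisfy
\[
\W[|\nu_n|](x_n)\le C,\qquad\W[\sigma_n](x_n)\to0,\qquad u_n(x_n)-v_n(x_n)\ge c .
\]
\end{theorem}

\begin{proof}
Write $x=(x',s)\in\R^{N-1}\times\R$, and put $b=\frac2{N-1-p}<\frac12$ and $d=\frac4{p-2}$. Let $n\ge4$ and $M\ge1$. The constants below are independent of $n$ and $M$.

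Fix $\varphi\in C_c^\infty(\{y\in\R^{N-1}:|y|<1\})$ with $\varphi(y)=y_1$ for $|y|\le\frac12$. Take $\vartheta\in C_c^\infty((1,n+2))$ equal to $1$ on $[2,n+1]$, with $\|\vartheta\|_{C^2}\le C$. Set
\[
v(x)=M\vartheta(s)\,s^d\varphi(s^bx'),\qquad\nu=-\Delta_pv .
\]
Both functions are supported in the tube $\mathcal T=\{1<s<n+2,\ |x'|<s^{-b}\}$, and $|\nu|\le CM^{p-1}s^{d(p-1)+bp}$. Hence $\int_{\{s<t\}}|\nu|\le CM^{p-1}t^{d(p-1)-1}$ for $t\ge1$. Since $d(p-1)-1<N-p$, we get
\[
\W[|\nu|]\le CM\qquad\text{on }Q=\{s=2,\ |x'|<1\}.
\]
Let $\sigma$ be the image of the normalized Lebesgue measure of $\{|y|<\frac12\}\times(n,n+1)$ under $(y,s)\mapsto(s^{-b}y,s)$. It has bounded density, and $\W[\sigma]\le Cn^{-\frac{N-p}{p-1}}$ on $Q$.

Let $u$ be the solution for $\nu+\sigma$, and put $z=u-v$ and $\mathcal E=\int z\,d\sigma$. Testing the difference of the equations with $z$ gives
\begin{equation}\label{ez}
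\int\big(|\nabla z|^p+|\nabla v|^{p-2}|\nabla z|^2\big)\le C\mathcal E .
\end{equation}
Take a cut-off function $\phi=\vartheta_1(s)\varphi_1(s^bx')$ which equals $1$ on $\mathcal T$, is supported in $\{\frac12<s<n+3,\ |x'|<2s^{-b}\}$, and satisfies $|\nabla\phi|\le Cs^b$. Then $\int|\nabla\phi|^p\le C\int_{1/2}^\infty s^{-2}ds\le C$. As $\nabla v=0$ wherever $\nabla\phi\ne0$,
\[
1=\int\phi\,d\sigma=\int|\nabla z|^{p-2}\nabla z\cdot\nabla\phi\le C\mathcal E^{\frac{p-1}p}.
\]
Thus $\mathcal E\ge c_1>0$.

Let $Z(s)$ be the mean of $z(s^{-b}y,s)$ over $\{|y|<\frac12\}$, so that $\int_n^{n+1}Z\,ds=\mathcal E$. For $2\le s\le n+1$ and $|x'|<s^{-b}/2$ we have $|\nabla v|\ge Ms^{d+b}$. Since $b(N-1)-(d+b)(p-2)=2b-2$, it follows that
\[
|Z'(s)|^2\le CM^{2-p}s^{2b-2}\int_{\R^{N-1}}|\nabla v|^{p-2}|\nabla z|^2dx' .
\]
Here $2b-2<-1$. The Cauchy--Schwarz inequality and \eqref{ez} give $\int_2^{n+1}|Z'|\le CM^{1-p/2}\mathcal E^{1/2}$. We fix $M$, independently of $n$, so large that this is at most $\mathcal E/2$. Then $Z(2)\ge\mathcal E/2\ge c_1/2$, and so $z\ge c_1/2$ at some point $x_n\in Q$.
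\end{proof}

\end{document}
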